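\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathcal H}
\newcommand{\La}{\Lambda}
\newcommand{\De}{\Delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\tl}{\tilde}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{Holomorphic functions on invariant manifolds\\ and the marked spectrum of complex H\'enon maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a pair of entire functions on the stable and unstable manifolds of a saddle of a complex H\'enon map, agreeing at the homoclinic points, comes from a polynomial under natural growth and equivariance assumptions. We deduce that a H\'enon map whose Jacobian is not a root of unity is determined by its marked multiplier spectrum, and that almost every H\'enon map is determined by its marked length spectrum.
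\end{abstract}

\section{Introduction}

The \emph{marked multiplier spectrum} of a holomorphic map records the multipliers of its periodic orbits, labeled by means of a topological conjugacy. The \emph{marked length spectrum} records only their moduli. In dimension one these are complete invariants: apart from exceptional maps, a conjugacy between Julia sets that preserves the lengths is conformal or anticonformal \cite{Su,PU,JX}. This is the rigid counterpart of the $\lambda$-lemma. Stable deformations are quasiconformal, and conformal invariants detect all the nontrivial ones.

In dimension two, the flexible half of this picture survives along curves. Firsova and Lyubich \cite{FL} showed that the critical loci of H\'enon maps close to quadratic polynomials with Cantor Julia sets are quasiconformally equivalent. Unstable manifolds also move quasiconformally in stable families \cite{BV,DL}. The rigid half has been missing. A conjugacy that is conformal along such curves lives on a fractal subset of $\C^2$, and there is no evident reason for it to extend.

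The known uniqueness theorems start from a conjugacy defined on all of $\C^2$. Lyubich and Robertson \cite{LR} used the critical locus to prove that, for certain strongly dissipative quadratic maps, a conjugacy respecting the two escape foliations is affine. Cantat and Dujardin proved that holomorphic conjugacies are polynomial \cite{CD1}, and treated real-analytic ones under a mild assumption \cite{CD2}. They also showed that the unmarked multiplier spectrum determines a H\'enon map up to finitely many choices \cite{CD3}.

In this paper we consider a topological conjugacy $h$ defined only on the Julia set $J^*$. The maps are arbitrary compositions of H\'enon maps, and no hyperbolicity is assumed. We prove the following (Theorems \ref{conformal} and \ref{spectrum}).
\begin{itemize}
\item If $h$ is conformal along the unstable manifold of one saddle, then it is the restriction of a polynomial automorphism.
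\item The same holds if $h$ preserves the multipliers of saddles and the Jacobian is not a root of unity. This covers all dissipative maps.
\item For almost every map, the moduli of the multipliers suffice, up to complex conjugation. In particular, bi-Lipschitz conjugacies are then polynomial or anti-polynomial.
\end{itemize}
By the first statement, the quasiconformal deformation of an unstable manifold in a hyperbolic family, such as that of \cite{FL}, is conformal only between polynomially conjugate maps. We do not know whether the restrictions in the last two statements are necessary.

The main tool is an algebraicity theorem (Theorem \ref{alg}). Its proof adapts the dimension count of Siegel and Andreotti \cite{An}, with potential theory on an unstable manifold in place of pseudoconcavity. The idea of reading a conjugacy from nonlinear terms of the spectrum goes back to Sullivan \cite{Su}; see also \cite{GR}. Expansions of multipliers along homoclinic orbits were used for rigidity in \cite{DKL,JX}. The linear cases are excluded by Lemmas \ref{nofol} and \ref{noconn}. These are counterparts, for structures defined only along invariant manifolds, of the absence of global invariant foliations and affine structures studied in \cite{CD2}.

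\section{Background}

\subsection{Notations}
We normalize $dd^c\log|t|=\delta_0$. The letter $C$ denotes constants that may change from line to line. When two maps $f$ and $g$ are conjugated by $h$, a tilde marks the quantity attached to $g$ at the corresponding point.

\subsection{H\'enon maps}
A \emph{H\'enon map} is a finite composition of maps $(x,y)\mapsto(P(x)-ay,x)$, with $P$ monic of degree at least $2$ and $a\ne0$. Every polynomial automorphism of $\C^2$ of positive entropy is polynomially conjugate to one \cite{FM}. This applies to $f^{-1}$, so each statement below has a twin with ``stable'' and ``unstable'' exchanged.

Let $d=\deg f$. We write $K^\pm$ for the sets of points with bounded forward and backward orbits, $G^\pm$ for the Green functions, $T^\pm=dd^cG^\pm$, and $J^*$ for the closure of the set of saddles.

Let $p$ be a saddle fixed point with multipliers $|\mu|>1>|\nu|$. Parametrize its invariant manifolds by $\psi^u,\psi^s:\C\to\C^2$, so that $f\psi^u(t)=\psi^u(\mu t)$ and $f\psi^s(s)=\psi^s(\nu s)$. Put
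\[
u=G^+\circ\psi^u,\qquad u^s=G^-\circ\psi^s,\qquad E=\partial\{u>0\}.
\]
The function $u$ is continuous, subharmonic, harmonic off $E$, and satisfies $u(\mu t)=d\,u(t)$. The set $E$ is nonpolar and $\mu E=E$. A homoclinic point $q$ has two parameters $t(q)$ and $s(q)$. Let $\HH$ be the set of transverse homoclinic points.

A \emph{laminar piece} is a current $S=\int[\sigma]\,d\lambda(\sigma)$ in a bidisk with the following properties. The leaves $\sigma$ form a compact family of disjoint graphs in $K^+$, and $\lambda$ has no atoms. The potential of $S$ is continuous and $S\wedge T^-\neq0$. Almost every $\sigma$ is a limit of graphs that lie in $W^s(p)$ and are disjoint from $\sigma$.

We use the following facts.
\begin{itemize}
\item[(H1)] $G^+=\log^+\|z\|+O(1)$ on $K^-$. Near the part of $K^-$ where $G^+$ is large, there is a holomorphic function $\phi$ with $\log|\phi|=G^+$, $\phi\circ f=\phi^d$ and $\frac12\le\|d\phi\|\le2$ \cite{HOV,BS1}.
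\item[(H2)] No algebraic curve is invariant under $f$ \cite{BS1}. Hence $W^u(p)$ and $\HH$ are Zariski dense.
\item[(H3)] $T^-$ is the only positive $dd^c$-closed current of mass $1$ on $\mathbb P^2$ supported in the closure of $K^-$ \cite{DS}.
\item[(H4)] $\HH$ is dense in $J^*$, and $t(\HH)$ is a dense subset of $E$ (\cite[\S9]{BLS}, \cite[\S5]{DL}).
\item[(H5)] There is a laminar piece $S\le T^+$, formed by the local stable manifolds of a Pesin box \cite[\S\S4, 8, 9]{BLS}.
\item[(H6)] If a smooth disk has an isolated intersection with a graph $\sigma$, then every graph close enough to $\sigma$ and disjoint from it cuts the disk transversally near that point \cite[Lemma 6.4]{BLS}.
\end{itemize}
Only countably many leaves of a laminar piece $S$ can contain an open part of $W^u(p)$. So by (H6), $(\psi^u)^*S$-almost every $t$ is a limit of parameters of points of $\HH$ lying on the approximating graphs.

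\subsection{Homoclinic points}
For a homoclinic point $q$, set
\[
\De(q)=\frac{\det\big((\psi^u)'(t(q)),(\psi^s)'(s(q))\big)}{\det\big((\psi^u)'(0),(\psi^s)'(0)\big)}.
\]
Then $\De(fq)=\De(q)$, and $\De(q)\ne0$ exactly when $q\in\HH$.

For every $N\ge1$ there is a holomorphic chart $(x,y)$ at $p$ in which $\psi^u(t)=(t,0)$, $\psi^s(s)=(0,s)$, and
\begin{equation}\label{nf}
f(x,y)=\Big(\mu x\big(1+A(w)+O((xy)^N)\big),\ \nu y\big(1+B(w)+O((xy)^N)\big)\Big).
\end{equation}
Here $w=x^iy^j$ is the nonconstant monomial of least degree with $\mu^i\nu^j=1$, if there is one, and $A,B$ are polynomials vanishing at $0$. To obtain this chart, take the formal Poincar\'e--Dulac conjugacy and keep the monomials $x^ay^b$ with $\min(a,b)\le N+1$. This part converges. Indeed, the coefficient $\Phi_b(x)$ of $y^b$ solves an equation
\[
\nu^b\Phi_b(\mu x)=Df(\psi^u(x))\Phi_b(x)+(\text{convergent series}),
\]
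all of whose formal solutions converge since $|\mu|>1$. The coefficients of $x^a$ are treated in the same way.

Suppose that $w$ is absent or divisible by $(xy)^N$; this is automatic for $N=1$. Then the Jacobian of the chart is constant modulo $(xy)^N$, because it is invariant under $(\mu x,\nu y)$ modulo that ideal. Put $\kappa=\max(|\mu|^{-1},|\nu|)$. Along a passage of $n$ steps through the chart we have $xy=O(\kappa^n)$. Hence, uniformly on a small bidisk,
\begin{equation}\label{pass}
f^n(\mu^{-n}x,y)=\big(x(1+O(n\kappa^{nN})),\ \nu^ny(1+O(n\kappa^{nN}))\big).
\end{equation}

At a homoclinic point $q$ on the $y$-axis, $dx/dt=\De(q)$. At one on the $x$-axis, $dy/ds=\De(q)$. So \eqref{pass} gives, for any homoclinic point $q_1$ and locally uniformly in $\tau\in\C$,
\begin{equation}\label{incl}
f^n\psi^u\big(t(q_1)+\mu^{-n}\tau\big)\to\psi^u\big(\De(q_1)\tau\big).
\end{equation}
Thus for $q_1,q\in\HH$ and large $n$ there is a unique point $q_1*_nq\in\HH$ whose $n$-th iterate lies on a small stable disk around $q$ and for which
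\begin{equation}\label{concat}
t(q_1*_nq)=t(q_1)+\mu^{-n}\big(t(q)/\De(q_1)+o(1)\big).
\end{equation}
Its stable direction tends to that of $q_1$. Its orbit follows the orbit of $q_1$ and then that of $q$, and it is the only orbit doing so. Therefore a conjugacy between Julia sets commutes with $*_n$, provided that the images of $q_1$ and $q$ are transverse.

\subsection{Horseshoes}
Arbitrarily close to the orbit of a point of $\HH$ there is a horseshoe $\La\subset J^*$ containing $p$. We call the local manifolds $W^{s}_\eps(z)$ and $W^{u}_\eps(z)$, $z\in\La$, \emph{plaques}. The traces of $\La$ on plaques are uniformly perfect, hence uniformly nonpolar, and the holonomies between them are bi-H\"older. On a plaque contained in $W^s(p)$ or $W^u(p)$, the homoclinic points of $\La$ are dense in the trace.

The parameter $t$ is univalent on a plaque $W^u_\eps(z)\subset W^u(p)$. By the Koebe theorem, this plaque corresponds to a region lying between two disks of radii comparable to $\eps/\|(\psi^u)'\|$, and $\|(\psi^u)''\|\le C\|(\psi^u)'\|^2$ at $z$.

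Take a probability measure on $\La\cap W^u_\eps(p)$, supported close to $p$, that gives mass $O(r^\delta)$ to disks of radius $r$. Together with the stable plaques it defines a laminar piece. Here $S\wedge T^-\ne0$ near $p$, because on each leaf $G^-$ vanishes at a point but not identically. We let $\HH_\eps$ be the set of points of $\HH$ lying on $W^s_\eps(z)$ for some $z\in\La\cap W^u_\eps(p)$.

\section{Algebraicity of functions on the invariant manifolds}

Let $h:J^*_f\to J^*_g$ be a topological conjugacy between H\'enon maps. Assume that $p$ and $h(p)$ are saddle fixed points, that $h(\HH_f)=\HH_g$, and that $h$ preserves both parameters $t$ and $s$ of these points. The case $g=f$, $h=\mathrm{id}$ is allowed.

\begin{theorem}\label{alg}
Let $\Gamma^u,\Gamma^s:\C\to\C^k$, $k\ge0$, be entire maps such that $\Gamma^u(t(q))=\Gamma^s(s(q))$ for $q\in\HH$, and
\[
\log^+\|\Gamma^u\|\le C(u+1),\qquad \log^+\|\Gamma^s\|\le C(u^s+1).
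\]
Put $\Psi^u=(\psi^u,\tl\psi^u,\Gamma^u)$. Assume that $\Psi^u(\mu t)=F(\Psi^u(t))$ for a polynomial automorphism $F$ of $\C^{4+k}$. Then $\Psi^u=\Theta\circ\psi^u$ for a polynomial map $\Theta$.
\end{theorem}

We will show that a polynomial which is small on the plaques of a horseshoe is small on the whole Julia set. The next two lemmas concern $f$ alone, and we write $\psi=\psi^u$.

\begin{lemma}\label{equi}
Let $\gamma_j\ge0$ be compactly supported functions on $\C$, each either smooth or a Green function extended by zero. Assume that the measures $dd^c\gamma_j$ have bounded total variation, that $m_j=\int\gamma_j\,dd^cu\to\infty$, and that $u\le Cm_j$ on the support of $\gamma_j$. Then for every laminar piece $S$ and every test function $\chi$ in its bidisk,
\[
\frac1{m_j}\int\gamma_j\,\psi^*(\chi S)\to\int\chi\,S\wedge T^-.
\]
\end{lemma}

\begin{proof}
Define positive currents by $\langle R_j,\alpha\rangle=m_j^{-1}\int\gamma_j\psi^*\alpha$. Then
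\[
\langle R_j,dd^c\varphi\rangle=m_j^{-1}\int\varphi\circ\psi\;dd^c\gamma_j .
\]
Taking $\varphi=\frac12\log(1+\|z\|^2)$ and using (H1), we see that the mass of $R_j$ tends to $1$. Taking $\varphi$ smooth on $\mathbb P^2$, we see that all limits are $dd^c$-closed. By (H3), $R_j\to T^-$.

We may assume that $\chi$ has small support. Then $S=dd^cv$ near this support, where $v$ is a continuous plurisubharmonic function on $\C^2$, equal to $C\log\|z-z_0\|+C'$ outside a ball. Let $v'$ be a mollification of $v$, with $e=v-v'$ satisfying $|e|\le\delta<1$. The displayed formula gives $\langle R_j,dd^c(v+v')\rangle\le C$. Hence
\[
\langle R_j,de\wedge d^ce\rangle=\tfrac12\langle R_j,dd^c(e^2)\rangle-\langle R_j,e\,dd^ce\rangle\le C\delta .
\]
Write $\chi\,dd^ce=dd^c(\chi e)-e\,dd^c\chi-d\chi\wedge d^ce-de\wedge d^c\chi$. The Cauchy--Schwarz inequality yields $|\langle R_j,\chi\,dd^ce\rangle|\le C\sqrt\delta$, uniformly in $j$. The assertion holds for the smooth form $dd^cv'$, and we let $\delta\to0$.
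\end{proof}

\begin{lemma}\label{prop}
For every small $\eps$ there are $R_0,\theta>0$ with the following property. Let $R\ge R_0$, and let $D\subset\{u\le R\}$ be a bounded regular domain. Let $t_0\in D$ be a point whose harmonic measure $\omega$ satisfies
\[
\int u\,d\omega-u(t_0)\ge R/10 .
\]
If $\Phi$ is an entire map, $L\ge0$, and $\log\|\Phi\|$ is at most $M$ on $D$ and at most $M-L$ on $t(\HH_\eps)$, then $\log\|\Phi(t_0)\|\le M-\theta L$.
\end{lemma}

\begin{proof}
Let $S$ be the laminar piece of the horseshoe, and let $0\le\chi\le1$ be a test function with small support, equal to $1$ near $p$. The measure $m=\psi^*(\chi S)$ is supported in the closure of $t(\HH_\eps)$. Let $\rho$ be its Green potential in $D$.

The Green function $\gamma$ of $D$ with pole $t_0$ satisfies $\int\gamma\,dd^cu=\int u\,d\omega-u(t_0)$. Applying Lemma \ref{equi} to a hypothetical sequence of counterexamples, we get $\rho(t_0)\ge cR$ for $R\ge R_0$, where $c>0$ and $R_0$ are independent of $D$ and $t_0$.

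On the other hand, $m\le dd^c(v\circ\psi)$, with $v$ as in the previous proof. So $\rho$ is at most the oscillation of $v\circ\psi$ on $D$, which is at most $CR$ by (H1). The maximum principle off the support of $m$ gives $\log\|\Phi\|\le M-L\rho/(CR)$ on $D$. Take $\theta=c/C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{alg}]
Put $\Psi^s=(\psi^s,\tl\psi^s,\Gamma^s)$. Then $\Psi^u(t(q))=\Psi^s(s(q))$ for $q\in\HH$. Let $Z$ be the closure of the set of these points; it is compact. By (H4), the set $E$ is the same for $f$ and $g$.

\smallskip
\emph{Step 1: bounds on plaques.} Choose $\La$ so close to the orbit of a point of $\HH$ that $h(\La)$ is hyperbolic. Let $z\in\La$ be homoclinic. For a small fixed $\delta$, there is a homoclinic point $z'\in\La\cap W^u_\delta(z)$ at a definite distance from $z$, and $h(z')$ lies on the unstable plaque of $h(z)$. The difference $t(z')-t(z)$ is the same for both maps. The Koebe theorem gives $\|(\tl\psi^u)'\|\le C\|(\psi^u)'\|$ at $t(z)$. Hence, for small $\eps$, the function $u+\tl u$ is uniformly bounded on the parameters of the plaques $W^u_\eps(z)$. The same holds on the stable side.

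Let $P$ be a polynomial on $\C^{4+k}$ of degree at most $n$, with $|P|\le1$ on $Z$. By (H1) and the growth assumption, $\log|P\circ\Psi^u|-Cn(u+\tl u)$ is bounded above. It is subharmonic off the nonpolar set $E$, and nonpositive on $E$. Therefore
\begin{equation}\label{BW}
\log|P\circ\Psi^u|\le Cn(u+\tl u)\quad\text{on }\C,
\end{equation}
and likewise for $\Psi^s$. In particular, $|P|\le e^{Cn}$ on all these plaques.

\smallskip
\emph{Step 2: interpolation.} Work in a chart at $p$. Fix $\eps$ and then $\delta$ small. The stable plaques through $\La\cap W^u_\delta(p)$ contain graphs over $|y|<\eps$ lying in $|x|<\eps/8$. The unstable plaques through $\La\cap W^s_\delta(p)$ contain graphs over $|x|<\eps$ lying in $|y|<\eps/8$.

Put $m=\lfloor n^{5/4}\rfloor$ and $m'=\lfloor n^{3/2}\rfloor$. By uniform perfectness, we can choose $m$ homoclinic points of $\La\cap W^s_\delta(p)$ at mutual distances at least $m^{-C}$. Suppose that $P\circ\Psi^u$ vanishes to order $m'$ at each of them. These are $mm'$ linear conditions on $P$. We claim that for large $n$ they force $P=0$ on $Z$. If not, normalize so that $\sup_Z|P|=1$.

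By the Schwarz lemma, $|P|\le e^{Cn}8^{-m'}$ on the part $|x|\le\eps/8$ of the $m$ unstable graphs through the chosen points. Let $\sigma\subset W^s(p)$ be one of the stable graphs. It meets these $m$ graphs at points of $\HH$, where $\Psi^u$ and $\Psi^s$ agree. The $y$-coordinates of these points lie in $|y|<\eps/8$ and are $m^{-C}$-separated. Lagrange interpolation with Hermite's remainder gives, on $\sigma\cap\{|y|\le\eps/4\}$,
\[
|P\circ\Psi^s|\le e^{Cn}\big(m^{Cm}8^{-m'}+(3/7)^m\big)\le e^{Cn}2^{-m}.
\]
So $|P\circ\Psi^u|\le e^{Cn}2^{-m}$ on $t(\HH_{\eps'})$ for a small fixed $\eps'$. Since $h^{-1}$ is uniformly continuous, the same holds on the corresponding set for $g$, with a smaller $\eps'$.

\smallskip
\emph{Step 3: propagation.} Fix $R$ large enough for Lemma \ref{prop} to apply to both maps. Let $t_0\in E$, and let $D$ be the component of $\{u<R,\ \tl u<R,\ |t|<T\}$ containing $t_0$. For large $T$, the circle $|t|=T$ has harmonic measure less than $1/3$. So one of the sets $\{u=R\}$, $\{\tl u=R\}$ has harmonic measure at least $1/3$. Apply Lemma \ref{prop} to the corresponding map. With \eqref{BW}, it gives
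\[
\log|P\circ\Psi^u(t_0)|\le Cn-\theta m\log2\le-1
\]
for large $n$, uniformly in $t_0\in E$. This contradicts the normalization and proves the claim.

Thus the restrictions to $Z$ of polynomials of degree at most $n$ form a space of dimension $O(n^{11/4})=o(n^3)$. Hence the Zariski closure $\Sigma$ of $Z$ has dimension at most $2$.

\smallskip
\emph{Step 4: $\Sigma$ is a graph.} Since $E$ has accumulation points, $\Sigma$ is also the Zariski closure of $\Psi^u(\C)$. So it is irreducible and $F$-invariant. By (H2), its projection $\pi$ to the first factor $\C^2$ is dominant, and $\pi F=f\pi$ on $\Sigma$.

Let $Y\subset\C^2$ be the smallest algebraic set outside which $\pi$ is a finite unramified covering. It is $f$-invariant, hence finite by (H2). Since $\C^2\setminus Y$ is simply connected and $\Sigma$ is irreducible, the covering has degree one. Its inverse is regular on $\C^2\setminus Y$, and therefore polynomial.
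\end{proof}

\section{Application to rigidity}

\subsection{Rigidity theorems}
Let $f$ and $g$ be H\'enon maps, and let $h:J^*_f\to J^*_g$ be a topological conjugacy. We say that $h$ is \emph{polynomial} if it is the restriction of a polynomial automorphism of $\C^2$. By (H2), this automorphism conjugates $f$ to $g$. We say that $h$ is \emph{anti-polynomial} if $\bar h$ is polynomial.

\begin{theorem}\label{conformal}
Let $p$ and $h(p)$ be saddles. Assume that, in the linearizing parameters, the restriction of $h$ to $W^u(p)\cap J^*_f$ has the form $t\mapsto ct+o(t)$ with $c\ne0$. Then $h$ is polynomial.
\end{theorem}

\begin{theorem}\label{spectrum}
Assume that $h$ maps the saddles of $f$ onto those of $g$.
\begin{enumerate}
\item If $h$ preserves their multipliers, and the Jacobian of $f$ is not a root of unity, then $h$ is polynomial.
\item If $h$ preserves the moduli of their multipliers, and $f$ has a saddle for which $\mu,\nu,\bar\mu,\bar\nu$ are multiplicatively independent, then $h$ is polynomial or anti-polynomial.
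\end{enumerate}
\end{theorem}

The assumption on $f$ in the second part holds almost everywhere (Proposition \ref{generic}), and $g$ is arbitrary. In the proofs we pass to iterates, so that the chosen saddle $p$ is fixed.

\subsection{The stable direction along an unstable manifold}

\begin{lemma}\label{nofol}
No holomorphic line field along a neighborhood of $p$ in $W^u(p)$, transverse to $W^u(p)$, is tangent to $W^s(p)$ at all the points of $\HH$ in that neighborhood.
\end{lemma}

\begin{proof}
Such a field would be invariant, by the identity theorem, and so would extend to all of $W^u(p)$. Write $\psi=\psi^u$, and span the field by an entire map $e:\C\to\C^2$ with $\det(\psi',e)=1$. Then
\[
e_n(t):=Df^n(\psi(t))\,e(t)=\nu^ne(\mu^nt).
\]

We first show that the set $B=\{t:\sup_n\|e_n(t)\|<\infty\}$ has full $dd^cu$-measure. Take $S$ as in (H5), and a test function $0\le\chi\le1$ with $c_0=\int\chi S\wedge T^->0$. For $\psi^*S$-almost every $t$, the vector $e(t)$ is tangent to the leaf of $S$ through $\psi(t)$, by approximation with points of $\HH$. The forward iterates of the leaf are bounded, so $t\in B$ by the Cauchy estimates. Since $\mu B=B$, the measures
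\[
d^{-j}(\mu^j)^*\psi^*(\chi S)\le dd^cu
\]
are carried by $B$. Apply Lemma \ref{equi} to $\gamma_j(t)=\gamma(\mu^{-j}t)$, with $\gamma$ a test function. It shows that these measures converge to $c_0\,dd^cu$. Their densities are bounded, so they converge weakly in $L^\infty(dd^cu)$. Hence the complement of $B$ is null.

Next we show that $\partial G^+(e)=0$ on $\{u>0\}$. The idea comes from the lower bound for Lyapunov exponents in \cite{BS5}. Let $u(t_0)>0$. Let $\gamma$ and $\omega$ be the Green function and the harmonic measure of $\{u>0\}$ at $t_0$. Outside a small disk around $t_0$ we have $\gamma\le Cu$, by the maximum principle. The function $Cu-\gamma$ is then subharmonic there, so $\omega\le C\,dd^cu$. Since $E$ is nonpolar and $\mu E=E$, the harmonic measure of the circle $|t|=T$ decays like a power of $T$. So the sub-mean inequality for $\omega$ holds for subharmonic functions of at most logarithmic growth, and $\log(2+|t|)$ is $\omega$-integrable.

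By (H1), $\|Df^n(z)\|\le C^ne^{(d^n-1)G^+(z)}$ on $K^-$. This gives first $\log\|e\|\le u+C\log(2+|t|)$, and then
\[
\varphi_n:=\log\|e_n\|-d^nu\le C\big(n+\log(2+|t|)\big).
\]
The function $\varphi_n$ is subharmonic on $\{u>0\}$, and $\varphi_n^+/n\to0$ almost everywhere for $\omega$. By dominated convergence, $\varphi_n(t_0)\le o(n)$. If $\partial G^+(e(t_0))\neq0$, then applying $d\phi$ to $e_n(t_0)$ gives $\varphi_n(t_0)\ge n\log d-O(1)$, a contradiction.

Finally, let $z\in K^-$ have large $G^+$, and let $v\in\ker d\phi(z)$. The Jacobian is constant and $f^*d\phi=d\,\phi^{d-1}d\phi$, so
\[
\|Df(z)v\|\le Ce^{-(d-1)G^+(z)}\|v\|.
\]
On the remaining compact part of $K^-$, $Df$ is bounded. Thus $\|e(\mu t)\|\le C\|e(t)\|$ for all $t$, and $e$ is a polynomial. The same estimate gives $e(\mu^nt_0)\to0$. So $e=0$, which is absurd.
\end{proof}

In a chart \eqref{nf}, let $q\in\HH$ lie on the $x$-axis. Then $W^s(p)$ is near $q$ a graph $x=X(y)$. We write $X'(q)$ and $X''(q)$ for the derivatives of $X$ at $0$. For $q\in\HH$ on the $y$-axis, the graph $y=Y(x)$ of $W^u(p)$ defines $Y'(q)$ and $Y''(q)$. By Lemma \ref{nofol} and its twin, $X'$ is not a polynomial function of $t(q)$ on any neighborhood of $0$, and $Y'$ does not vanish identically on any such neighborhood.

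\subsection{Proof of Theorem \ref{conformal}}

\begin{prop}\label{oneside}
Let $p$ and $h(p)$ be saddle fixed points. Assume that $h(\HH_f)=\HH_g$, and that $\tl t=ct$ on $\HH_f$ for a constant $c$. Then $h$ is polynomial.
\end{prop}

\begin{proof}
Rescale so that $c=1$. Then $\tl\mu=\mu$, and $\tl\De=\De$ by \eqref{concat}. We will show that $\tl s/s$ is constant.

Fix $k\ge1$ with $|\mu|^{-k}<\min(|\nu|,|\tl\nu|)$. In a chart \eqref{nf}, the first component of $f$ is $\mu x+b(x)y+O(x^2y^2)$, with $b=O(x^2)$. The substitution $x\mapsto x+\eta(x)y$ replaces $b$ by $b(x)+\nu\eta(\mu x)-\mu\eta(x)$. Since $|\nu\mu^j|>|\mu|$ for $j>k$, we can make $b$ a polynomial of degree at most $k$, while keeping the form \eqref{nf} with $N=1$. Do the same for $g$.

Let $q_1\in\HH$ lie on the $y$-axis, with parameters $t_1,s_1$. On a small fixed disk, define
\[
(a_n(\tau),y_n(\tau))=f^n\psi^u\big(t_1+\mu^{-n}\tau/\De(q_1)\big).
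\]
By \eqref{pass}, $a_n(\tau)\to\tau$ and $\nu^{-n}y_n\to s_1$. Hence
\[
a_{n+1}(\tau)=\mu a_n(\tau/\mu)+\nu^ns_1b(\tau/\mu)+o(|\nu|^n).
\]
Let $Q_n$ be the Taylor polynomial of $a_n$ of degree $k$. The Schwarz lemma gives
\[
\|a_{n+1}-Q_{n+1}\|\le|\mu|^{-k}\|a_n-Q_n\|+o(|\nu|^n),
\]
so $a_n=Q_n+o(|\nu|^n)$.

For $q\in\HH$ with small $t(q)$, let $\tau_n(q)\to t(q)$ be the value of $\tau$ corresponding to $q_1*_nq$. It is the same for $f$ and $g$. At this value $a_n=X(y_n)$, so
\[
Q_n(\tau_n(q))=t(q)+\nu^ns_1X'(q)+o(|\nu|^n).
\]
Choose $k+2$ distinct points $q$, and take divided differences of order $k+1$ at the nodes $\tau_n(q)$. This kills $Q_n$, and the divided difference of the values $t(q)$ is the same for both maps. We obtain
\[
\nu^ns_1\big([X']+o(1)\big)=\tl\nu^n\tl s_1\big([\tl X']+o(1)\big),
\]
where the brackets denote divided differences at the nodes $t(q)$.

By Lemma \ref{nofol}, some choice of the points has $[X']\ne0$, and some choice has $[\tl X']\ne0$. Hence $|\tl\nu|=|\nu|$. For the first choice we then get $[\tl X']\ne0$, $\tl\nu=\nu$, and $\tl s_1/s_1=[X']/[\tl X']$. The right side does not depend on $q_1$, and every orbit in $\HH$ enters the $y$-axis. So after rescaling, $\tl s=s$ on $\HH$.

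Theorem \ref{alg}, with no additional functions and $F=f\times g$, gives a polynomial map $\Theta$ with $\tl\psi^u=\Theta\circ\psi^u$. Exchanging $f$ and $g$ gives its inverse. Finally, $\Theta=h$ on $\HH$, hence on $J^*_f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{conformal}]
The map $H:t\mapsto\tl t$ satisfies
\[
H(t)=\tl\mu^nH(\mu^{-n}t)=(\tl\mu/\mu)^n(ct+o(1)).
\]
Hence $\tl\mu=\mu$ and $H(t)=ct$. We rescale so that $c=1$.

Let $q_1,q\in\HH_f$. The $n$-th iterate of $h(q_1*_nq)$ tends to $h(q)$. By \eqref{concat}, and by \eqref{incl} applied to $g$, it also tends to $\tl\psi^u\big(\De(hq_1)t(q)/\De(q_1)\big)$. So $\De(hq_1)=\De(q_1)\ne0$. By symmetry $h(\HH_f)=\HH_g$, and Proposition \ref{oneside} applies.
\end{proof}

\subsection{Multipliers near homoclinic orbits}

Let $q$ be homoclinic. Consider points $z_n\to q$ with $f^nz_n=z_n$, such that $f^jz_n$ lies in the chart for $k\le j\le n-k$, with $k$ fixed. By \eqref{pass} and the Cauchy estimates, a passage of $m$ steps through the chart has differential $\mu^m(\partial_x\otimes dx+o(1))$. Composing with the remaining $2k$ iterates, we get
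\begin{equation}\label{trace}
\operatorname{tr}Df^n(z_n)=\mu^n\big(\De(q)+o(1)\big).
\end{equation}
If $q\in\HH$, such points exist and are saddles.

\begin{definition}
For a saddle $p$, let $N(p)$ be the least integer $N$ with $\kappa^N<|\mu^{-2}\nu^2|$. We call $p$ \emph{nonresonant} if $\mu^i\nu^j\ne1$ whenever $i,j\ge1$ and $\min(i,j)<N(p)$.
\end{definition}

Let $q_1,q_2\in\HH$ lie on the $y$-axis and the $x$-axis respectively. Put $s_1=s(q_1)$ and $t_2=t(q_2)$. Along the graph $y=Y(x)$ through $q_1$, and the graph $x=X(y)$ through $q_2$, write
\[
\frac{dx}{dt}=\De(q_1)e^{U(x)},\qquad\frac{dy}{ds}=\De(q_2)e^{V(y)},
\]
with $U=U_1x+U_2x^2+\cdots$ and $V=V_1y+V_2y^2+\cdots$. Set $\alpha=\mu^{-n}$, $\beta=\nu^n$, and
\[
\ell_n=\log\frac{\De(q_1*_nq_2)}{\De(q_1)\De(q_2)}.
\]

Suppose that $p$ is nonresonant, and take $N=N(p)$, which is at least $5$. By \eqref{pass}, we may replace $f^n$ by its linear part, with error $O(n\kappa^{nN})$. The $n$-th iterate of $q_1*_nq_2$ is then the solution $(x,y)$ of $x=X(y)$, $y=\beta Y(\alpha x)$. The two tangent vectors there are
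\[
\De(q_1)e^{U(\alpha x)}\big(1,\alpha\beta Y'(\alpha x)\big),\qquad \De(q_2)e^{V(y)}\big(X'(y),1\big).
\]
Therefore, up to $O(n\kappa^{nN})$,
\begin{equation}\label{exp}
\ell_n=U(\alpha x)+V(y)+\log\big(1-\alpha\beta Y'(\alpha x)X'(y)\big)=\sum_{i,j}c_{ij}\alpha^i\beta^j .
\end{equation}
Setting $\beta=0$ or $\alpha=0$ gives
\begin{equation}\label{pure}
c_{i0}=U_i(q_1)\,t_2^i,\qquad c_{0j}=V_j(q_2)\,s_1^j .
\end{equation}
If $U_1=U_2=V_1=V_2=0$, then
\begin{equation}\label{mixed}
\begin{gathered}
c_{11}=-Y'(q_1)X'(q_2),\\
c_{21}=-t_2Y''(q_1)X'(q_2),\qquad c_{12}=-s_1Y'(q_1)X''(q_2).
\end{gathered}
\end{equation}

\begin{lemma}\label{nonres}
If the Jacobian of $f$ is not a root of unity, then $f$ has a nonresonant saddle.
\end{lemma}

\begin{proof}
If the Jacobian has modulus $1$, a relation $\mu^i\nu^j=1$ forces $i=j$, which is excluded. Otherwise, we may invert $f$ and assume that $|\mu\nu|<1$. Suppose that all saddles are resonant, and fix one of them, $p$.

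Let $q\in\HH$, and let $z_n$ be as in \eqref{trace}. The Lyapunov exponents of $z_n$ tend to those of $p$. So for large $n$, the resonances of $z_n$ range over a finite set independent of $q$, and are proportional to that of $p$. Hence there is a pair $I>J$, independent of $q$, such that $\mu^I\nu^J=1$ holds for $p$ and for these $z_n$. The product of the multipliers of $z_n$ is $(\mu\nu)^n$. So \eqref{trace} gives $\De(q)^{I-J}=1$. Since $\ell_n\to0$, it follows that $\ell_n=0$ for all large $n$.

We compute $\ell_n$ up to $o(|\alpha\beta|)$, using \eqref{nf} with $N$ large. Note that $\beta/\alpha\to0$ exponentially. At the point $(\alpha x,y)$, the monomial $w=x^iy^j$ takes the value $\beta^jx^iy^j$. Hence
\[
f^n(\alpha x,y)=\big(x+A_1n\beta x^{i+1}y,\ \beta y\big)+O(n^2|\beta|^2),
\]
where the constant $A_1$ is $0$ if $j\ge2$. Repeating the computation of \eqref{exp}, we first find $\ell_n=\alpha U_1t_2+o(|\alpha|)$. So $U_1=0$, and then
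\[
0=\ell_n=\Pi_n(t_2)+\beta W(q_2)\big(s_1+\alpha Y'(q_1)t_2\big)-\alpha\beta Y'(q_1)X'(q_2)+o(|\alpha\beta|).
\]
Here $\Pi_n$ is a polynomial of bounded degree, independent of $q_2$; it collects the contributions of $U$ and $A_1$. The number $W(q_2)$ is the sum of $V_1(q_2)$ and the $y$-derivative at $q_2$ of the logarithm of the Jacobian of the chart.

Take divided differences of high order in $t_2$. The terms of order $\beta$ show that $W$ is a polynomial in $t_2$. The terms of order $\alpha\beta$ then show that $Y'(q_1)X'(q_2)$ is a polynomial in $t_2$. For $q_1$ with $Y'(q_1)\neq0$, this contradicts Lemma \ref{nofol}.
\end{proof}

\begin{lemma}\label{noconn}
At a nonresonant saddle, the functions $U_1$, $V_1$, $X''$, $Y''$ cannot all vanish identically near $p$.
\end{lemma}

\begin{proof}
Assume that they do. Let $\Gamma$ be the Christoffel symbols, in the coordinates of $\C^2$, of the flat connection of the chart. Thus its geodesics satisfy $z''+\Gamma(z',z')=0$. Along the two axes, \eqref{nf} gives
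\begin{equation}\label{law}
\Gamma(fz)(Df\,v,Df\,v)=Df\,\Gamma(z)(v,v)-D^2f(v,v).
\end{equation}
Also $\operatorname{tr}\Gamma(v,\cdot)=0$ there, because the Jacobian of the chart is constant modulo $(xy)^N$. By \eqref{law}, $\Gamma$ extends to entire maps $\Gamma^u(t)$ and $\Gamma^s(s)$ along $W^u(p)$ and $W^s(p)$.

Our assumption says that at each point of $\HH$, both $\psi^u$ and $\psi^s$ satisfy the geodesic equation, for $\Gamma^u$ as well as for $\Gamma^s$. A trace-free symmetric bilinear map $\C^2\times\C^2\to\C^2$ is determined by its values on $(v_1,v_1)$ and $(v_2,v_2)$, for a basis $v_1,v_2$. Hence $\Gamma^u=\Gamma^s$ on $\HH$. By the Koebe bound and the uniform transversality on $\La$, this common value is bounded on the homoclinic points of $\La$.

We verify the growth assumption of Theorem \ref{alg} in two steps. For $z\in\La\cap W^s(p)$, let $M(z)$ be the supremum of $\log^+\|\Gamma^s\|$ on $W^s_\eps(z)$. Choose $k$ with $f^kW^s_{2\eps}(z)\subset W^s_\eps(f^kz)$ for all $z\in\La$. The function $\Gamma^s$ is bounded on the trace of $\La$, which is uniformly nonpolar. The two-constants theorem on $W^s_{2\eps}(z)$ and \eqref{law} give
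\[
M(z)\le(1-\theta')M(f^kz)+C
\]
for some $\theta'>0$. Since $f^nz\to p$ along $W^s(p)$, the function $M$ is uniformly bounded. So $\Gamma^u$ is bounded on $t(\HH_\eps)$.

Next, fix $R\geq R_0$ as in Lemma \ref{prop}. Let $M_n$ be the maximum of $\log^+\|\Gamma^u\|$ on $\{u\le R,\ |t|\le|\mu|^n\}$. By \eqref{law}, $M_{n+1}\le M_n+C$. Let $u(t_0)\le R/4$ and $|t_0|\le|\mu|^n$. Let $D$ be the component of $\{u<R,\ |t|<|\mu|^{n+j}\}$ containing $t_0$. The set $\{u\ge R\}$ contains its own image under multiplication by $\mu^n$. So for a large $j$ independent of $n$, the set $\{u=R\}$ has harmonic measure at least $1/2$ at $t_0$. Lemma \ref{prop} gives
\[
\log^+\|\Gamma^u(t_0)\|\le(1-\theta)M_{n+j}+C .
\]
Every point in the definition of $M_n$ is $\mu^2t_0$ for such a $t_0$. Hence $M_n\le(1-\theta)M_n+C$, and $\Gamma^u$ is bounded on $\{u\le R\}$. Iterating \eqref{law} now gives $\log^+\|\Gamma^u\|\le C(u+1)$. The bound for $\Gamma^s$ follows by symmetry.

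Apply Theorem \ref{alg} with $g=f$, and with $F$ given by \eqref{law}. It shows that $\Gamma^u$ is the restriction of a polynomial torsion-free connection on $\C^2$. By (H2), this connection is invariant. Along the $x$-axis its curvature is an invariant holomorphic tensor. A nonzero term $x^k$ in it would force one of
\[
\mu^{k+1}\nu=1,\qquad \mu^k\nu^2=1,\qquad \mu^{k+2}=1 ,
\]
and all three are impossible. So the curvature vanishes on $W^u(p)$, and hence everywhere.

The developing map of this flat connection is a local biholomorphism $\C^2\to\C^2$ that semiconjugates $f$ to $(x,y)\mapsto(\mu x,\nu y)$. It sends every bounded orbit to $0$. This is impossible, since homoclinic points accumulate at $p$.
\end{proof}

\subsection{Proof of Theorem \ref{spectrum}}
In case 1, let $p$ be given by Lemma \ref{nonres}. In case 2, let $p$ be the saddle in the statement. In both cases $p$ and $h(p)$ are nonresonant.

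Apply \eqref{trace} to $z_n$ and $h(z_n)$. For $q\in\HH_f$ we get $\De(hq)=\De(q)$ in case 1, and $|\De(hq)|=|\De(q)|$ in case 2. By symmetry, $h(\HH_f)=\HH_g$. Hence $\tl\ell_n=\ell_n$ in case 1, and $\Re\tl\ell_n=\Re\ell_n$ in case 2.

We compare the expansions \eqref{exp}. The error term is smaller than $|\alpha\beta|^2$ by an exponential factor. In case 1, the numbers $\mu^{-i}\nu^j$ with $i+j<N$ are distinct, so $\tl c_{ij}=c_{ij}$ for $i,j\le2$. In case 2, their moduli are distinct, so
\begin{equation}\label{real}
\Re\big(\tl c_{ij}(\tl\mu^{-i}\tl\nu^j)^n\big)=\Re\big(c_{ij}(\mu^{-i}\nu^j)^n\big)\qquad\text{for all }n\text{ and }i,j\le2 .
\end{equation}
For $(i,j)\neq(0,0)$ the number $\mu^{-i}\nu^j$ is not real. So $|\tl c_{ij}|=|c_{ij}|$ whenever $c_{ij}\ne0$.

We claim that, after replacing both maps by their inverses if necessary, there are $q_0\in\HH$, $i\in\{1,2\}$ and $c\ne0$ such that
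\begin{equation}\label{rel}
\tl t^{\,i}=c\,t^i\quad\text{(case 1)},\qquad|\tl t|=c\,|t|\quad\text{(case 2)}
\end{equation}
holds at $q_0$, and at $q_0*_nq$ for every $q\in\HH$ and all large $n$.

Suppose first that one of $U_1,U_2,V_1,V_2$ is not identically zero near $p$. By symmetry we may take it to be $U_i$. Then \eqref{pure} gives \eqref{rel} at all points of $\HH$ with small $t$.

Suppose now that all four vanish. Then they also vanish for $g$. In case 1 this is immediate. In case 2, assume for instance that $\tl U_i(q_1)\ne0$. By \eqref{pure} and \eqref{real}, the argument of $\tl t$ takes finitely many values on the points of $\HH$ near $p$. Applying this to $q*_nq$ and using \eqref{concat}, we see that $\De(hq)$ is real for every $q\in\HH$. Thus $\tl\ell_n$ is real. The terms of its expansion have distinct moduli, so $\tl c_{i0}\tl\mu^{-in}$ is real. By \eqref{real} it is also purely imaginary, a contradiction.

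So \eqref{mixed} holds for both maps. By Lemma \ref{noconn} and symmetry, we may assume that $Y''(q_1)\ne0$ for some $q_1$. By Lemma \ref{nofol}, $Y'(q_1')\neq0$ for some $q_1'$. Consider the points $q_2$ with $X'(q_2)\neq0$; such points exist by the same lemma. Comparing the coefficients $c_{11}$ for the pair $(q_1',q_2)$ shows that $\tl X'/X'$ is constant on these points (in case 2, constant in modulus). Comparing the coefficients $c_{21}$ for $(q_1,q_2)$ then gives \eqref{rel} at these points. If $q_0$ is one of them, so is $q_0*_nq$ for large $n$. This proves the claim.

Substitute \eqref{concat} into \eqref{rel} and take logarithms. For every $q\in\HH$, the quantity
\[
\frac{\tl\mu^{-n}\,\tl t(q)}{\De(hq_0)\,\tl t(q_0)}-\frac{\mu^{-n}\,t(q)}{\De(q_0)\,t(q_0)}
\]
is $o(|\mu|^{-n})$ in case 1, and its real part is $o(|\mu|^{-n})$ in case 2. In case 1, it follows that $\tl t/t$ is constant. In case 2, $\mu$ is not real, so either $\tl\mu=\mu$ and $\tl t/t$ is constant, or $\tl\mu=\bar\mu$ and $\tl t/\bar t$ is constant. Proposition \ref{oneside}, applied to $h$ or to $\bar h$, completes the proof. \qed

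\subsection{Consequences}

\begin{prop}\label{generic}
Fix the degrees of the factors. Outside a set of H\'enon maps of measure zero and first category, the numbers $\mu,\nu,\bar\mu,\bar\nu$ are multiplicatively independent for every saddle.
\end{prop}

\begin{proof}
Consider the variety of maps with a marked fixed point of $f^n$ and an ordering of its multipliers. Each irreducible component is finite and surjective over the parameter space. If a nontrivial relation $\mu^i\nu^j\bar\mu^k\bar\nu^l=1$ holds on an open part of a component, then $\mu^i\nu^j$ and $\mu^k\nu^l$ are constant on that component.

Take factors $(x^{d_m}-R^{d_m}-a_my,\,x)$, with $R$ large and $|a_m|\le1$. All periodic points are then saddles. As $a_1\to0$, the stable multiplier tends to $0$ and the unstable one stays bounded. As $R\to\infty$, the unstable one tends to $\infty$. So no nontrivial monomial in the multipliers is constant. Each of the countably many relations therefore holds only on a proper real algebraic subset.
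\end{proof}

\begin{corollary}
A conjugacy $h:J^*_f\to J^*_g$ is polynomial or anti-polynomial in each of the following cases.
\begin{enumerate}
\item It is bi-Lipschitz, and $f$ has a saddle as in Theorem \ref{spectrum}(2).
\item It is real differentiable, with invertible differential, at one saddle that has a nonreal multiplier.
\end{enumerate}
\end{corollary}

\begin{proof}
Homoclinic orbits approach a saddle at the rates $|\nu|^n$ and $|\mu|^{-n}$. An orbit that approaches a fixed point at an exponential rate does so at the rate given by one of its eigenvalues. So a bi-Lipschitz conjugacy maps saddles onto saddles and preserves the moduli of their multipliers. The first case follows from Theorem \ref{spectrum}.

In the second case, the same argument shows that $h(p)$ is a saddle. We may assume that $\mu$ is not real. The tangent directions to $W^u(p)\cap J^*$ at $p$ then span $\C$ over $\mathbb R$. So the differential along $W^u(p)$ is a real linear map conjugating multiplication by $\mu$ to multiplication by $\tl\mu$. Such a map is complex linear or antilinear, and Theorem \ref{conformal} applies to $h$ or $\bar h$.
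\end{proof}

\end{document}
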